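\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem*{takeaway}{Takeaway}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\LE}{L_{\mathrm{E}}}
\newcommand{\myparagraph}[1]{\par\medskip\noindent\textbf{#1.}}

\title{Can patterns with few variables be learned\\ from arbitrary examples?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of learning a pattern language from labelled examples, when the pattern has a fixed number $k$ of variables. In 1989, Kearns and Pitt gave a polynomial-time algorithm under the assumption that the words substituted for different variables are drawn independently. We show that no assumption on the distribution is needed, for any $k$. Moreover, these languages can be learned online in polynomial time, with a number of mistakes that is polynomial in the length of the pattern and independent of the lengths of the examples. The same holds for arbitrary finite unions of $k$-variable patterns, and for existential positive queries over word equations with $k$ quantified variables. We also show that a one-variable pattern with the fewest errors on a given sample can be found in polynomial time.
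\end{abstract}

\section{Introduction}

One of the oldest tasks in computational learning theory is to infer a template from strings that were produced by filling it in. Angluin~\cite{angluin80} formalized templates as \emph{patterns}: words made of letters and variables. The language of a pattern consists of the words obtained by substituting words for its variables, with the same word used at all occurrences of a variable. The learner sees the results of the substitutions, but is not told which parts of them came from the variables.

\begin{example}[Two variables]\label{ex:intro}
The pattern $p=x\,a\,y\,x$ generates $baabba$, by taking $x=ba$ and $y=b$. It does not generate $baab a$ with $x=b$, but it could still do so with another substitution, and all of them have to be considered. A word can also have several explanations: $a^7$ arises from $(x,y)=(a,a^4)$ and from $(x,y)=(a^2,a^2)$.
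\end{example}

When the number of variables is unbounded, pattern languages cannot be learned in polynomial time in Valiant's model~\cite{valiant} unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, whichever efficiently evaluable hypotheses are used~\cite{schapire}. It is therefore natural to fix the number $k$ of variables, while allowing patterns of any length and any number of occurrences of each variable. For this setting, Kearns and Pitt~\cite{kearnspitt} gave a polynomial-time algorithm that outputs a union of $k$-variable patterns. Their algorithm is not distribution-free. It requires the $k$ words substituted in a positive example to come from a product distribution.

\begin{example}[Correlated substitutions]\label{ex:correlated}
Let the target be $p=x\,y\,x$. Suppose that $y=xa$ in half of the positive examples, and $y=bx$ in the other half. This distribution is far from a product, and the examples do not look like typical instances of $p$: they are instances of $xxax$ and of $xbxx$. In general, the substitutions can satisfy many different word equations, each on its own part of the distribution.
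\end{example}

The result of Kearns and Pitt leaves two questions, which to our knowledge have remained open for every $k\ge2$:
\begin{itemize}
\item Can $k$-variable pattern languages be learned in polynomial time under \emph{every} distribution?
\item Can they be learned with polynomially many mistakes when the examples are chosen by an adversary?
\end{itemize}

\myparagraph{Main contributions}
We answer both questions positively. For each $k$ we give a deterministic polynomial-time online learner whose mistake bound is polynomial in the size of the target alone (Theorem~\ref{thm:online}). It handles every language defined by an existential positive query over word equations with $k$ quantified variables. Distribution-free learning follows, as does exact learning from equivalence queries. By a separate combinatorial argument, we also remove the product assumption while keeping the hypotheses of Kearns and Pitt, namely unions of $k$-variable patterns (Theorem~\ref{thm:union}).

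Both proofs rest on the same phenomenon. The substitutions behind the positive examples fall into polynomially many groups, and in each group a \emph{constant} number of substitutions accounts for all the others. A learner can afford to try every way of explaining a constant number of examples.

Finally, we consider fitting a sample with a single pattern. We show that this takes polynomial time for $k=1$, even when errors are allowed (Theorem~\ref{thm:single}). For $k\ge2$ we do not settle this last problem, but we reduce it to a well-known question on word equations.

\myparagraph{Organization}
Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:prelims} fixes notation. The online learner is in Section~\ref{sec:online}. Sections~\ref{sec:union} and~\ref{sec:single} treat unions of patterns and single patterns, and can be read independently of Section~\ref{sec:online}. Section~\ref{sec:discussion} lists what remains open. The appendices contain the more routine proofs.

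\section{Related work}\label{sec:related}

The closest result is that of Kearns and Pitt~\cite{kearnspitt} described above. Other positive results in probabilistic models, such as~\cite{rz,cjrsz}, also restrict the distribution. In the online model, Inago and Arimura~\cite{inago} learn one-variable patterns in polynomial time, with a mistake bound that depends on the lengths of the examples. Goldman and Kwek~\cite{goldmankwek} use Littlestone's Winnow algorithm~\cite{littlestone} to learn unions of a constant number of patterns, provided that each pattern has one variable, or that the lengths of the substituted words are fixed in advance. We allow any fixed number of variables, any number of patterns in a union, and substitutions of any length.

Angluin~\cite{angluin80} showed how to find a longest one-variable pattern for a set of \emph{positive} examples in polynomial time. Ko and Hua~\cite{kohua} identified an obstacle to extending her method to two variables. Fitting positive and negative examples is $\Sigma_2^p$-complete for unrestricted patterns~\cite{kotzeng}. The one-variable case is studied in~\cite{sakamoto}, and we know of no earlier polynomial-time algorithm for it.

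Our proofs use several existing tools. The encoding of word equations as linear equations over $\Q(X)$, and the observation that minors of this encoding degenerate only on certain hyperplanes of lengths, are due to Saarela~\cite{saarela}. Our features are in the spirit of the closure algorithm for intersection-closed classes~\cite{hsw}. They are combined by Winnow, with features created on demand as in Blum's infinite attribute model~\cite{blum}. Section~\ref{sec:union} uses the prefix-code form of the defect theorem~\cite{defect}, followed by a greedy covering argument and Occam's razor~\cite{occam}. In Section~\ref{sec:single} we use a technique that Benedikt and Mansutti~\cite{bm} apply to fitting over automatic structures: all examples are processed in parallel, and finite VC dimension bounds the number of reachable joint states. In our setting, the bound on the dimension comes from a theorem of Nowotka and Saarela~\cite{ns}.

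\section{Preliminaries}\label{sec:prelims}

Throughout, we fix $k\ge1$ and a finite alphabet $\Sigma$, whose letters we identify with the integers $1,\dots,s$. Constants in $O(\cdot)$ may depend on $k$ and $s$. The empty word is $\lambda$. A \emph{factor} of a word is a contiguous, possibly empty, subword.

\subsection{Patterns and queries}

A \emph{term} is a finite word over letters and variables. A \emph{substitution} maps variables to words in $\Sigma^*$, and extends to terms as a morphism that fixes the letters. It is \emph{non-erasing} if it maps no variable to~$\lambda$.

\begin{definition}[Pattern languages]
A \emph{$k$-variable pattern} is a term $p$ whose variables are among $x_1,\dots,x_k$. Its \emph{language} $L(p)$ is the set of words $\sigma(p)$ with $\sigma$ non-erasing. Its \emph{erasing language} $\LE(p)$ is the set of words $\sigma(p)$ with $\sigma$ arbitrary.
\end{definition}

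Our online learner works for a larger class. Its quantifiers range over factors of the input, as in the logic FC of Freydenberger and Peterfreund~\cite{fc}.

\begin{definition}[$k$-queries]
A \emph{$k$-query} is a formula $\phi(x_0)=\exists x_1\dots\exists x_k\,\psi$, where $\psi$ is built with $\wedge$ and $\vee$ from \emph{equations} $\alpha=\beta$ and \emph{length atoms} $|\alpha|=|\beta|$ and $|\alpha|\ne|\beta|$. Here $\alpha,\beta$ are terms with variables among $x_0,\dots,x_k$. The \emph{size} of $\phi$ is its number of symbols.

An \emph{assignment for} a word $w$ is a substitution $\sigma$ such that $\sigma(x_0)=w$ and $\sigma(x_1),\dots,\sigma(x_k)$ are factors of $w$. It is a \emph{witness} if it satisfies $\psi$. The language $L(\phi)$ consists of the words that have a witness.
\end{definition}

A word $w$ has at most $(|w|+1)^{2k}$ assignments.

\begin{example}[Patterns as queries]\label{ex:queries}
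The language $\LE(p)$ is defined by $\exists x_1\dots\exists x_k\,(x_0=p)$. For $L(p)$ we add the conjunct $|x_i|\ne|\lambda|$ for each variable $x_i$ of $p$. Existential quantifiers distribute over disjunction. Hence a union of any number of such languages is defined by a $k$-query of size linear in the total size of the patterns.
\end{example}

\subsection{Learning models}

In \emph{online learning}~\cite{littlestone}, the learner receives an arbitrary sequence of words. For each word it predicts whether the word is in the target language, and is then told the answer. We count its wrong predictions.

In \emph{PAC learning}~\cite{valiant}, the learner is given $\varepsilon,\delta\in(0,1)$ and a bound on the size of the target. It draws independent examples from an unknown distribution on $\Sigma^*$, labelled by the target. With probability at least $1-\delta$ it must return a hypothesis whose \emph{error}, the probability of misclassifying a fresh example, is at most $\varepsilon$. Hypotheses must be evaluable in polynomial time.

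A \emph{sample} is a pair $(S^+,S^-)$ of disjoint finite sets of words. A language \emph{fits} it if it contains $S^+$ and is disjoint from $S^-$.

\section{Learning with polynomially many mistakes}\label{sec:online}

\begin{takeaway}
Among assignments whose lengths satisfy the same small linear relations, word equations behave like linear equations in dimension $k+2$. This yields a polynomial-time learner for $k$-queries that makes no assumption on the examples.
\end{takeaway}

\begin{theorem}\label{thm:online}
There is a deterministic online learner with the following property. If the target is defined by a $k$-query of size $n$, then the learner makes $O(n^{(k+2)(k+4)})$ mistakes on every sequence of words. Each round takes time polynomial in $n$ and in the length of the longest word seen so far. The learner need not know $n$.
\end{theorem}

By Example~\ref{ex:queries}, the theorem applies to erasing and non-erasing $k$-variable pattern languages, and to their finite unions. Standard conversions~\cite{angluin88,littlestone}, spelled out in Appendix~\ref{app:pac}, give the following.

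\begin{corollary}\label{cor:pac}
Languages of $k$-queries, and in particular $k$-variable pattern languages, are PAC learnable in polynomial time under every distribution. The number of examples is polynomial in $n$, $1/\varepsilon$ and $\log(1/\delta)$, regardless of their lengths. These languages are also exactly learnable in polynomial time from $O(n^{(k+2)(k+4)})$ equivalence queries with polynomial-time evaluable hypotheses.
\end{corollary}

The proof of Theorem~\ref{thm:online} has three steps. We first attach to each assignment a vector space that records the equations it satisfies. We then use small sets of assignments to define \emph{features}, which are simple tests on words. Lastly, we let Winnow find the useful features among all those that can be built from its past mistakes.

For the rest of the section, the target is $\phi=\exists x_1\dots\exists x_k\,\psi$, the number $n$ is a known upper bound on its size, and $d=k+2$. Vectors of length $d$ are indexed by $0,\dots,k+1$. The last coordinate will stand for the letters.

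\subsection{Word equations as linear constraints}

For a word $w=a_0\cdots a_{m-1}$, let $P_w=\sum_{t<m}a_tX^t$. The map $w\mapsto P_w$ is injective because letters are non-zero, and $P_{uv}=P_u+X^{|u|}P_v$. For an assignment $\sigma$, put
\[
\ell(\sigma)=\bigl(|\sigma(x_0)|,\dots,|\sigma(x_k)|,1\bigr),
\qquad
P(\sigma)=\bigl(P_{\sigma(x_0)},\dots,P_{\sigma(x_k)},1\bigr).
\]
Let $V$ be the $\Q$-vector space of $d$-tuples of polynomials in $Y_0,\dots,Y_{k+1}$ that have degree less than $n$ in each variable. Its dimension is $\Delta=dn^d$. For $f\in V$ and $\ell\in\N^d$, we write $f[\ell]\in\Q[X]^d$ for the result of substituting $X^{\ell_i}$ for each $Y_i$. Define
\[
K(\sigma)=\bigl\{f\in V:\ \langle f[\ell(\sigma)],P(\sigma)\rangle=0\bigr\}.
\]
This is a $\Q$-subspace of $V$. It is a proper subspace, as it does not contain the unit vector $e_{k+1}$. For a set $T$ of assignments, possibly for different words, let $K(T)=\bigcap_{\sigma\in T}K(\sigma)$, with $K(\emptyset)=V$.

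The next lemma is Saarela's encoding~\cite{saarela}, with an extra coordinate for letters.

\begin{lemma}\label{lem:encoding}
For every equation $\alpha=\beta$ whose sides have length at most $n$, there is $f_{\alpha,\beta}\in V$ such that, for all assignments $\sigma$, we have $\sigma(\alpha)=\sigma(\beta)$ if and only if $f_{\alpha,\beta}\in K(\sigma)$.
\end{lemma}

\begin{proof}
For a variable $x_i$, put $\iota(x_i)=i$ and $c(x_i)=1$. For a letter $a$, put $\iota(a)=k+1$ and $c(a)=a$. For a term $\alpha=z_1\cdots z_m$ with $m\le n$, let
\[
D(\alpha)=\sum_{t=1}^m c(z_t)\,Y_{\iota(z_1)}\cdots Y_{\iota(z_{t-1})}\,e_{\iota(z_t)}\ \in V.
\]
Then
\[
\langle D(\alpha)[\ell(\sigma)],P(\sigma)\rangle
=\sum_{t=1}^m X^{|\sigma(z_1\cdots z_{t-1})|}P_{\sigma(z_t)}
=P_{\sigma(\alpha)}.
\]
Take $f_{\alpha,\beta}=D(\alpha)-D(\beta)$.
\end{proof}

The dimension of $V$ grows with $n$, so it gives no constant bound on descending chains of spaces $K(T)$. We obtain such a bound by working over $\Q(X)$. To do so, we need to compare assignments with different lengths.

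\begin{definition}[Profile]
The \emph{profile} of an assignment $\sigma$ is
\[
R(\sigma)=\bigl\{v\in\{-dn,\dots,dn\}^d:\ \langle v,\ell(\sigma)\rangle=0\bigr\}.
\]
\end{definition}

\begin{lemma}\label{lem:rank}
For every set $W\subseteq V$, the rank over $\Q(X)$ of $\{f[\ell(\sigma)]:f\in W\}$ depends only on $W$ and on the profile of $\sigma$.
\end{lemma}

\begin{proof}
Let $\ell=\ell(\sigma)$. The rank is the largest order of a minor, of a matrix with rows in $W$, that remains non-zero after substituting $X^{\ell_i}$ for each $Y_i$. A minor has order at most $d$, so it is a polynomial $\sum_u g_uY^u$ with exponents $u\in\{0,\dots,dn\}^d$. The substitution turns it into $\sum_u g_uX^{\langle u,\ell\rangle}$. Two exponents $u,u'$ give the same power of $X$ exactly when $u-u'\in R(\sigma)$. So the partition of the exponents according to their power of $X$ is determined by the profile. The minor vanishes exactly when its coefficients sum to zero on each class of this partition.
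\end{proof}

For a profile $R$, we denote this rank by $\rk_R(W)$. It lies between $0$ and $d$.

\begin{lemma}\label{lem:drop}
If $\sigma$ has profile $R$, and $W\subseteq V$ is a set not contained in $K(\sigma)$, then
\[
\rk_R\bigl(W\cap K(\sigma)\bigr)<\rk_R(W).
\]
\end{lemma}

\begin{proof}
The $\Q(X)$-linear form $\langle\,\cdot\,,P(\sigma)\rangle$ vanishes on $f[\ell(\sigma)]$ for every $f\in W\cap K(\sigma)$, and hence on the span of these vectors. It does not vanish on $g[\ell(\sigma)]$ for $g\in W\setminus K(\sigma)$. So $g[\ell(\sigma)]$ lies outside that span.
\end{proof}

\subsection{Features}

\begin{definition}[Feature]
Let $T$ be a non-empty set of at most $d$ assignments with a common profile $R$. The \emph{feature} of $T$ is the pair $F(T)=(R,K(T))$. A feature $(R,K)$ \emph{accepts} a word $w$ if some assignment $\sigma$ for $w$ satisfies $R(\sigma)=R$ and $K\subseteq K(\sigma)$. It is \emph{safe} if it accepts only words of $L(\phi)$.
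\end{definition}

Features depend on $n$ but not on the target, so the learner can compute them. The next notion does depend on the target, and is used only in the analysis. Let $E$ be the set of vectors $f_{\alpha,\beta}$ for the equations $\alpha=\beta$ occurring in $\psi$, so that $|E|\le n$. The \emph{colour} of an assignment $\sigma$ is the pair
\[
\bigl(R(\sigma),\ E\cap K(\sigma)\bigr).
\]

\begin{lemma}\label{lem:safe}
If $T$ is a non-empty set of at most $d$ witnesses of the same colour, then $F(T)$ is safe.
\end{lemma}

\begin{proof}
Let $(R,Z)$ be the colour, and pick $\tau\in T$. Suppose that $F(T)$ accepts $w$ by way of an assignment~$\sigma$. Then $Z\subseteq K(T)\subseteq K(\sigma)$. By Lemma~\ref{lem:encoding}, $\sigma$ satisfies every equation of $\psi$ that $\tau$ satisfies.

A length atom of $\psi$ states that $\langle v,\ell\rangle$ is zero, or that it is non-zero, for a fixed $v\in\{-n,\dots,n\}^d$. Since $\sigma$ and $\tau$ have the same profile, they satisfy the same length atoms. The formula $\psi$ is monotone in its atoms and $\tau$ satisfies it. Hence $\sigma$ is a witness for $w$.
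\end{proof}

There are infinitely many assignments, but few colours, and the number of features is only exponential. Neither bound involves the lengths of the words.

\begin{lemma}\label{lem:count}
Let $C=(2dn+1)^{d^2}$ and $b=\lceil\log_2 C+\Delta^2\log_2(s+1)\rceil$. There are at most $C$ colours and at most $2^b$ features.
\end{lemma}

\begin{proof}
A profile $R(\sigma)$ is the intersection of $\{-dn,\dots,dn\}^d$ with the span of $R(\sigma)$. That span is orthogonal to $\ell(\sigma)\ne0$, so it is generated by $d-1$ elements of the profile. Thus there are at most $(2dn+1)^{d(d-1)}$ profiles.

Let $(R,Z)$ be the colour of $\sigma$. Choose $B\subseteq Z$ with $|B|\le d$ and $\rk_R(B)=\rk_R(Z)$. We claim that
\[
Z=\{f\in E:\ \rk_R(B\cup\{f\})=\rk_R(B)\}.
\]
The inclusion from left to right holds by the choice of $B$. If $f\in E\setminus Z$, then $(B\cup\{f\})\cap K(\sigma)=B$, and Lemma~\ref{lem:drop} shows that the two ranks differ. This proves the claim. So $Z$ is determined by $R$ and $B$, and there are at most $(n+1)^d\le(2dn+1)^d$ choices of $B$. The bound on colours follows.

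For the features, use the basis $\{Y^ue_i\}$ of $V$. The space $K(\sigma)$ is defined by one linear equation for each power $X^t$. In that equation, the coordinate of $Y^ue_i$ is multiplied by the coefficient of $X^t$ in $X^{\langle u,\ell(\sigma)\rangle}P(\sigma)_i$, which lies in $\{0,\dots,s\}$. Collect these equations for all $\sigma\in T$, keep a maximal linearly independent subset, and pad with zero rows. This presents $K(T)$ as the kernel of a $\Delta\times\Delta$ matrix with entries in $\{0,\dots,s\}$. Hence there are at most $C\,(s+1)^{\Delta^2}\le2^b$ features.
\end{proof}

\subsection{The learner}

The learner keeps a list $S$ of words and a \emph{pool} of weighted features. Both are initially empty. On receiving a word $w$, it proceeds as follows.
\begin{enumerate}
\item Let $A$ be the set of features in the pool that accept $w$. Predict that $w$ is in the target if and only if the total weight of $A$ is at least $1$.
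\item After a \emph{false positive}, set the weight of every feature in $A$ to $0$. These features stay in the pool.
\item After a \emph{false negative}, double the weight of every feature in $A$, and add $w$ to $S$. Then consider every non-empty set $T$ of at most $d$ assignments for words of $S$ that have a common profile. If $F(T)$ is not yet in the pool, insert it with weight $2^{-b}$.
\end{enumerate}
Nothing changes after a correct prediction.

\begin{proof}[Proof of Theorem~\ref{thm:online}]
\emph{False negatives.} For the analysis, we maintain for each colour $c$ a set $T_c$ of witnesses of that colour, initially empty. At a false negative on a word $w$, choose a witness $\sigma$ for $w$, and let $c=(R,Z)$ be its colour. There are two cases.

If $K(T_c)\not\subseteq K(\sigma)$, we add $\sigma$ to $T_c$. By Lemma~\ref{lem:drop}, this strictly decreases $\rk_R(K(T_c))$. So this case occurs at most $d$ times per colour. In particular $|T_c|\le d$ at all times, and the sets $T_c$ take at most $Cd$ non-empty values during the whole run.

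Otherwise $K(T_c)\subseteq K(\sigma)$. Then $T_c$ is non-empty, because $K(\sigma)\ne V$. Its elements are assignments for words that were added to $S$ in earlier rounds, so $F(T_c)$ is already in the pool. This feature accepts $w$, by way of $\sigma$. Its weight is therefore less than $1$, and is doubled in this round. By Lemma~\ref{lem:safe} the feature is safe, so its weight is never set to $0$. As the weight started at $2^{-b}$, this case occurs at most $b$ times for each value of $T_c$.

Altogether, the number of false negatives is at most $M_0=Cd(b+1)$.

\emph{False positives.} The total weight of the pool is initially $0$ and is never negative. By Lemma~\ref{lem:count}, all insertions together add at most $1$ to it. The doubling at a false negative adds less than $1$, and a false positive removes at least $1$. So there are at most $M_0+1$ false positives. The number of mistakes is thus at most
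\[
M(n)=2Cd(b+1)+1=O(n^{d^2+2d})=O(n^{(k+2)(k+4)}).
\]

\emph{Running time.} Let $N$ bound the lengths of the words seen so far. The number of sets $T$ considered in step~3, and so also the size of the pool, is at most $(|S|(N+1)^{2k}+1)^d$. Here $|S|$ is at most the number of mistakes, and $d$ is a constant. A profile can be listed in time polynomial in $n$ and $N$. The linear equations defining $K(\sigma)$ were given in the proof of Lemma~\ref{lem:count}, and only the powers $X^t$ with $t\le(dn+1)(N+1)$ contribute. Intersections, inclusions and equalities of the spaces involved can therefore be computed in polynomial time by Gaussian elimination. Acceptance of $w$ is decided by trying all assignments for $w$. So each round takes polynomial time.

\emph{Unknown size.} Run the learner with the size bounds $n'=1,2,4,\dots$, restarting with the next bound as soon as the current run has made more than $M(n')$ mistakes. The first run with $n'\ge n$ is never abandoned, and it has $n'<2n$. Summing $M(n')+1$ over the runs gives the same asymptotic bound.
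\end{proof}

\section{Fitting with unions of patterns}\label{sec:union}

\begin{takeaway}
Positive examples whose substitutions have the same lengths are covered by one specialization of the target, and this pattern can be read off from $2k$ of the examples. So unions of $k$-variable patterns suffice for distribution-free learning.
\end{takeaway}

The hypotheses of Section~\ref{sec:online} are weighted votes of features. We now return to the hypotheses used by Kearns and Pitt. As in their result, the bounds depend on the lengths of the positive examples.

\begin{theorem}\label{thm:union}
There is a polynomial-time algorithm with the following property. Let $(S^+,S^-)$ be a sample that is fitted by $L(p)$ or by $\LE(p)$, for some $k$-variable pattern $p$. Suppose that $S^+$ is non-empty and that its words have length at most $N$. Given the sample, the algorithm returns $k$-variable patterns $\pi_1,\dots,\pi_t$ of length at most $N$ such that $L(\pi_1)\cup\dots\cup L(\pi_t)$ fits the sample and
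\[
t\le1+(N+1)^k\ln|S^+|.
\]
\end{theorem}

\begin{corollary}\label{cor:union}
Given a bound $N\ge2$ on the length of positive examples, erasing and non-erasing $k$-variable pattern languages are PAC learnable by unions of $k$-variable patterns, in polynomial time and under every distribution. The number of examples is
\[
O\bigl(\varepsilon^{-1}\bigl(N^{k+1}\log(N/\varepsilon)+\log(1/\delta)\bigr)\bigr).
\]
\end{corollary}

The corollary is derived in Appendix~\ref{app:occam}. If the pattern has length $n$ and the substituted words have length at most $l\ge1$, then positive examples have length at most $nl$.

\subsection{Reading a pattern off a stack of words}

The \emph{stack} of words $w_1,\dots,w_r$ of equal length is the word over $\Sigma^r$ whose $j$th \emph{row} is $w_j$. We identify $a\in\Sigma$ with the \emph{diagonal} letter $(a,\dots,a)$.

A \emph{dictionary} is a set $B$ of at most $k$ non-empty words over $\Sigma^r$ such that none of them begins with a diagonal letter, and none is a prefix of another. Then $\Sigma\cup B$ is a prefix code. So each word of $(\Sigma\cup B)^*$ has a unique factorization over $\Sigma\cup B$, which can be found from left to right. Given a numbering $b_1,b_2,\dots$ of $B$, the \emph{reading} of such a word is the pattern obtained from its factorization by replacing each $b_i$ with $x_i$.

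\begin{definition}[Candidate]
A pattern is a \emph{candidate} for $S^+$ if it is the reading of a stack $W$ of at most $2k$ words of $S^+$, with respect to a dictionary that consists of factors of $W$.
\end{definition}

There are $O(|S^+|^{2k}(N+1)^{2k})$ candidates. They have length at most $N$, and they can be listed in polynomial time.

\begin{example}[Correlated substitutions, continued]
In Example~\ref{ex:correlated}, the substitutions $(x,y)=(a,aa)$ and $(x,y)=(b,ba)$ give the words $aaaa$ and $bbab$. Their stack is $\binom ab\binom ab\,a\,\binom ab$. With the dictionary $\{\binom ab\}$, its reading is $x_1x_1ax_1$.
\end{example}

We need the following form of the defect theorem~\cite{defect}.

\begin{lemma}\label{lem:dictionary}
For every set $U$ of at most $k$ words over $\Sigma^r$, there is a dictionary $B$ with $U\subseteq(\Sigma\cup B)^*$.
\end{lemma}

\begin{proof}
Start with $B=U\setminus\{\lambda\}$. As long as some element of $B$ has as a prefix a diagonal letter or another element of $B$, remove that prefix from it, and discard the result if it is empty or already present. Such a step decreases the total length of $B$. It does not increase $|B|$, and it does not shrink $(\Sigma\cup B)^*$. When no step applies, $B$ is a dictionary.
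\end{proof}

\begin{lemma}\label{lem:cover}
Let $p$ be a $k$-variable pattern, and let $w_j=\sigma_j(p)\in S^+$ for $j=1,\dots,r$. Suppose that, for every variable $x$ of $p$, the length $|\sigma_j(x)|$ does not depend on $j$. Then some candidate $\pi$ satisfies
\[
\{w_1,\dots,w_r\}\subseteq L(\pi)\subseteq\LE(p).
\]
If the $\sigma_j$ are non-erasing, then moreover $L(\pi)\subseteq L(p)$.
\end{lemma}

\begin{proof}
We first construct $\pi$ from all $r$ words, and then show that $2k$ of them suffice.

For each variable $x$ of $p$, let $U_x$ be the stack of $\sigma_1(x),\dots,\sigma_r(x)$. The stack $W$ of $w_1,\dots,w_r$ is obtained from $p$ by replacing each $x$ with $U_x$. By Lemma~\ref{lem:dictionary}, there is a dictionary $B$ such that every $U_x$ lies in $(\Sigma\cup B)^*$. Delete the elements of $B$ that are not used in the factorization of any $U_x$. The remaining ones are factors of $W$. Number them $b_1,b_2,\dots$ in order of non-decreasing length.

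Let $\theta(x)$ be the reading of $U_x$, and let $\pi=\theta(p)$, where $\theta$ fixes the letters. By uniqueness of factorizations, $\pi$ is the reading of $W$. The substitution that sends $x_i$ to the $j$th row of $b_i$ is non-erasing and maps $\pi$ to $w_j$. Hence $w_j\in L(\pi)$. For any substitution $\tau$ we have $\tau(\pi)=(\tau\circ\theta)(p)$, so $L(\pi)\subseteq\LE(p)$. If the $\sigma_j$ are non-erasing, then each $\theta(x)$ is non-empty, and so $L(\pi)\subseteq L(p)$.

It remains to select at most $2k$ rows such that the restrictions of the $b_i$ to these rows are distinct and form a dictionary. Select row $1$. For each $i$, select a row in which the first letter of $b_i$ differs from its first letter in row $1$. Now none of the restrictions begins with a diagonal letter.

Next consider $i=2,\dots,|B|$ in turn. Assume that the restrictions of $b_1,\dots,b_{i-1}$ to the selected rows are pairwise incomparable in the prefix order. Two prefixes of one word are comparable, so at most one of these restrictions is a prefix of the restriction of $b_i$. Suppose that this happens for $b_h$. Since $|b_h|\le|b_i|$ and $b_h$ is not a prefix of $b_i$, there is a row in which $b_h$ is not a prefix of $b_i$. Select that row. Selecting more rows preserves incomparability, so the restrictions of $b_1,\dots,b_i$ are now pairwise incomparable.

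We have selected at most $1+k+(k-1)=2k$ rows. Restricting the factorization of $W$ to them gives a factorization of the restricted stack over the restricted dictionary. By uniqueness, the reading of the restricted stack is again $\pi$. So $\pi$ is a candidate.
\end{proof}

\subsection{Covering the positive examples}

\begin{proof}[Proof of Theorem~\ref{thm:union}]
List the candidates, and discard every $\pi$ such that $L(\pi)$ meets $S^-$. Membership of a word in $L(\pi)$ is decided in polynomial time by trying all $k$-tuples of its factors. Then repeatedly choose a remaining candidate whose language contains the most uncovered words of $S^+$, until all of them are covered.

For the analysis, choose for each $w\in S^+$ a substitution $\sigma_w$ with $\sigma_w(p)=w$, non-erasing if the sample is fitted by $L(p)$. Group the words of $S^+$ according to the lengths that $\sigma_w$ gives to the variables of $p$. There are at most $q=(N+1)^k$ groups. By Lemma~\ref{lem:cover}, each group is covered by a candidate whose language is contained in the target. These candidates are not discarded.

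Consequently, each greedy step covers at least a fraction $1/q$ of the uncovered words. After $t$ steps at most $|S^+|e^{-t/q}$ words remain, and this is less than $1$ once $t>q\ln|S^+|$.
\end{proof}

\section{Fitting with a single pattern}\label{sec:single}

\begin{takeaway}
If independent systems of word equations in $k$ variables have bounded size, then a best-fitting $k$-variable pattern can be found in polynomial time. The hypothesis holds for $k=1$.
\end{takeaway}

The \emph{best-fit problem} asks, given an arbitrary sample, for a $k$-variable pattern that misclassifies the fewest examples. Solving it decides, in particular, whether some pattern fits the sample. The statements in this section hold for both erasing and non-erasing languages.

\begin{theorem}\label{thm:single}
The best-fit problem for one-variable patterns can be solved in polynomial time.
\end{theorem}

Word equations $E_1,\dots,E_m$ are \emph{independent} if there are substitutions $\sigma_1,\dots,\sigma_m$ such that $\sigma_i$ solves $E_j$ exactly when $i\ne j$. Let $h(k)$ be the supremum of the sizes of independent systems in the variables $x_1,\dots,x_k$, with letters allowed. Theorem~\ref{thm:single} follows from the next two statements.

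\begin{lemma}\label{lem:h1}
We have $h(1)\le4$.
\end{lemma}

This is a short consequence of the theorem of Nowotka and Saarela~\cite{ns}; see Appendix~\ref{app:h1}.

\begin{proposition}\label{prop:single}
If $h(k)$ is finite, then the best-fit problem for $k$-variable patterns can be solved in polynomial time.
\end{proposition}

\begin{proof}
Let $N$ be the length of the longest example. A pattern with more than $N$ occurrences of letters matches no example. If a variable occurs more than $N$ times, then in the non-erasing case the pattern matches no example, and in the erasing case deleting that variable does not change which examples are matched. Any word of $N+1$ letters is a pattern that matches no example. So it suffices to consider patterns of length at most $(k+1)N+1$.

Let $\Omega$ be the set of pairs $(\sigma,w)$ such that $w$ is an example and $\sigma$ maps each of $x_1,\dots,x_k$ to a factor of $w$ or to a letter. In the non-erasing case we require $\sigma$ to be non-erasing. The set $\Omega$ has polynomial size, and a pattern $q$ matches an example $w$ exactly when $\sigma(q)=w$ for some $(\sigma,w)\in\Omega$.

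Let $v(q)\in\N^{k+1}$ list the number of occurrences of each variable in $q$, followed by the total number of occurrences of letters. Define the \emph{state} of $q$ to be $(v(q),A(q))$, where
\[
A(q)=\{(\sigma,w)\in\Omega:\ \sigma(q)\text{ is a prefix of }w\}.
\]
The vector $v(q)$ determines $|\sigma(q)|$ for every $\sigma$. So the state of $q$ determines which examples $q$ matches. It also determines the state of $qz$, for each letter or variable $z$. We explore the states by breadth-first search from the empty pattern, to depth $(k+1)N+1$, and keep one pattern for each state. We then return a kept pattern with the fewest errors.

We must show that polynomially many states are reached. There are polynomially many vectors $v$, so fix one and let $\mathcal A=\{A(q):v(q)=v\}$. Following~\cite{bm}, we bound $|\mathcal A|$ through the VC dimension. Suppose that $\mathcal A$ shatters the distinct pairs $(\sigma_1,w_1),\dots,(\sigma_m,w_m)$. Choose patterns $q_0,\dots,q_m$ with vector $v$ such that $A(q_0)$ contains all these pairs, and $A(q_j)$ contains all of them except the $j$th. The words $\sigma_i(q_0)$ and $\sigma_i(q_j)$ have the same length, and the former is a prefix of $w_i$. Hence they are equal exactly when $i\ne j$.

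So the equations $q_0=q_j$ are independent, and $m\le h(k)$. By the Sauer--Shelah lemma~\cite{sauer,shelah}, a family of subsets of $\Omega$ that shatters no set of more than $h(k)$ elements has at most $(|\Omega|+1)^{h(k)}$ members. This is the required bound on $|\mathcal A|$.
\end{proof}

\begin{remark}\label{rem:angluin}
States record the length of the pattern. So if $h(k)$ is finite, the same search finds a longest $k$-variable pattern $p$ with $S^+\subseteq L(p)$, for non-empty $S^+$. This is the problem studied in~\cite{angluin80,kohua}.
\end{remark}

\section{Discussion}\label{sec:discussion}

\begin{table}[ht]
\centering
\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Target} & \textbf{Examples} & \textbf{Hypotheses} & \textbf{Source}\\
\hline
$k$-variable pattern & product substitutions & unions of patterns & \cite{kearnspitt}\\
one-variable pattern & adversarial & built from several patterns & \cite{inago,goldmankwek}\\
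\hline
$k$-query & adversarial & weighted features & Theorem~\ref{thm:online}\\
$k$-query & any distribution & weighted features & Corollary~\ref{cor:pac}\\
$k$-variable pattern & any distribution & unions of patterns & Corollary~\ref{cor:union}\\
best one-variable pattern & any sample & one pattern & Theorem~\ref{thm:single}\\
\hline
\end{tabular}
\caption{Polynomial-time algorithms, for fixed $k$.}\label{tab:summary}
\end{table}

Table~\ref{tab:summary} compares our results with earlier ones. Bounding the number of variables is by itself enough to make pattern languages efficiently learnable. By Schapire's theorem~\cite{schapire}, that restriction cannot simply be dropped. We have not tried to optimize the degrees of our polynomials, which are large even for small $k$.

The main question we leave open is whether a \emph{single} $k$-variable pattern can be fitted in polynomial time for $k\ge2$. By Proposition~\ref{prop:single}, it would suffice to bound the size of independent systems of word equations in terms of the number of variables, which is a long-standing problem in combinatorics on words~\cite{saarela,ns}. Conversely, suppose that fitting, or the problem in Remark~\ref{rem:angluin}, is NP-hard for some fixed $k$. Then either $\mathrm{P}=\mathrm{NP}$, or there are arbitrarily large independent systems in $k$ variables.

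A second question concerns negation. Lemma~\ref{lem:safe} uses the fact that equations occur only positively in a query. We do not know whether a mistake bound independent of the lengths of the examples can be achieved in polynomial time when negated equations are allowed.

\appendix

\section{Proof of Corollary~\ref{cor:pac}: from mistake bounds to PAC learning}\label{app:pac}

Let $M$ be the mistake bound of Theorem~\ref{thm:online}. The prediction rule of the learner is a polynomial-time evaluable hypothesis, and it changes only after a mistake.

For PAC learning, feed random examples to the learner. Stop as soon as one hypothesis has been correct on
\[
t=\lceil\varepsilon^{-1}\ln((M+1)/\delta)\rceil
\]
consecutive examples, and return that hypothesis. At most $M+1$ hypotheses are used, so at most $(M+1)t$ examples are drawn. Conditioned on the past, a hypothesis with error greater than $\varepsilon$ is correct on the next $t$ examples with probability at most $(1-\varepsilon)^t\le\delta/(M+1)$. A union bound shows that the returned hypothesis has error at most $\varepsilon$ with probability at least $1-\delta$.

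An equivalence query submits a hypothesis, and receives either confirmation that it equals the target or a word on which the two differ. We submit the current hypothesis and feed each counterexample to the learner. Every counterexample causes a mistake, so at most $M+1$ queries are made.

In both cases, the running time is polynomial in $n$, the number of words received and their maximum length. \qed

\section{Proof of Corollary~\ref{cor:union}: from fitting to PAC learning}\label{app:occam}

Draw $m$ examples and apply Theorem~\ref{thm:union}. If no example is positive, return the empty union. There are at most $(s+k+1)^N$ patterns of length at most $N$ with $k$ variables. So the output belongs to a class $H$, fixed before the sample is drawn, with
\[
\ln|H|\le\bigl(1+(N+1)^k\ln m\bigr)\ln\bigl((s+k+1)^N+1\bigr)=O\bigl(N^{k+1}(1+\ln m)\bigr).
\]
The probability that some member of $H$ with error greater than $\varepsilon$ fits the sample is at most $|H|e^{-\varepsilon m}$. This is at most $\delta$ when $m$ is a sufficiently large constant multiple of $\varepsilon^{-1}(N^{k+1}\log(N/\varepsilon)+\log(1/\delta))$.

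Kearns and Pitt use separate sources of positive and negative examples. To get error at most $\varepsilon$ on each source, apply the above to their equal mixture, with accuracy $\varepsilon/2$. \qed

\section{Proof of Lemma~\ref{lem:h1}: independent systems in one variable}\label{app:h1}

We identify a solution of a one-variable equation with the word substituted for the variable. A non-empty word is \emph{primitive} if it is not a power of a shorter word. We use three published results, all of which are stated in this form in~\cite{ns}.

\begin{fact}[\cite{ns}]\label{fact:three}
A one-variable word equation has either at most three solutions or infinitely many.
\end{fact}

\begin{fact}[\cite{lp}]\label{fact:infinite}
If a one-variable word equation has two different sides and infinitely many solutions, then its solution set is $(uv)^*u$ for some words $u,v$ with $uv$ primitive.
\end{fact}

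\begin{fact}[\cite{dp}]\label{fact:progression}
Let $uv$ be primitive. The solution set of a one-variable word equation contains either all of $(uv)^+u$ or at most one element of it.
\end{fact}

Every subsystem of an independent system is independent. So suppose, for a contradiction, that there are equations $E_1,\dots,E_5$ and words $t_1,\dots,t_5$ such that $t_i$ solves $E_j$ exactly when $i\ne j$. The words $t_i$ are pairwise distinct.

The equation $E_5$ has at least four solutions, and its sides differ because $t_5$ does not solve it. By Facts~\ref{fact:three} and~\ref{fact:infinite}, its solution set is $(uv)^*u$ with $uv$ primitive. At most one of $t_1,\dots,t_4$ equals $u$, so after renumbering we have $t_1,t_2,t_3\in(uv)^+u$. The equation $E_1$ is solved by $t_2$ and $t_3$ but not by $t_1$. This contradicts Fact~\ref{fact:progression}. \qed

\end{document}
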